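\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
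\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\vol}{\mathrm{vol}}

\title{Bost-Connes-Marcolli systems for Shimura varieties:\\
rigidity at infinite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Bost-Connes-Marcolli C*-algebra of a Shimura datum determines the
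adjoint group over $\Q$, as well as the commensurability class and the volume of the
Shimura variety. The time evolution is not needed: this information is already contained
in the $\mathrm{II}_1$ factor generated by any extremal state at infinite temperature.
The result follows from a rigidity theorem of Mostow type for von Neumann algebras. For an
adjoint semisimple $\Q$-group $G$ of any rank, without compact $\Q$-factors and with
symmetric space $X$, the crossed product of $L^\infty(X)$ by the rational points of $G$
determines $G$.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1995, Bost and Connes \cite{BC} built a quantum statistical mechanical system whose
equilibrium states carry the class field theory of $\Q$. Connes and Marcolli \cite{CM}
attached a similar system to $\GL_2$ and the modular tower, and Ha and Paugam \cite{HP}
extended the construction to Shimura data in general. The resulting Bost-Connes-Marcolli
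(BCM) system $(\Ac,\sigma_t)$ is meant to translate the arithmetic of a Shimura variety into
operator algebra. It is then natural to ask how much survives the translation. Can the
algebraic group and the variety be read off from $\Ac$?

In dimension zero the answer is known. For the systems that Ha and Paugam attach to number
fields, the question was raised by Cornelissen and Marcolli \cite{CoM}, and the C*-algebra
does determine the field, by work of Kubota and Takeishi \cite{KT} and of Bruce and Takeishi
\cite{BT}. In positive dimension, attention has gone mostly to the equilibrium states at
finite temperature \cite{CM,LLN,N1,Ab}. For $\GL_2$, the factors generated by extremal
states include the following ones.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\sc Inverse temperature & \sc Factor & \sc Reference\\
\hline
$\beta>2$ & type $\mathrm{I}_\infty$ & \cite{CM,HP}\\
\hline
$1<\beta\le 2$ & type $\mathrm{III}_1$ & \cite{LLN,N1}\\
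\hline
$\beta=0$ & type $\mathrm{II}_1$, determines the group over $\Q$ & this paper\\
\hline
\end{tabular}
\end{center}

At $\beta=0$ the KMS condition says that the state is a trace. One expects this phase to be
the most disordered of all. We show that it is rigid.

Let $G$ be an adjoint semisimple $\Q$-group without compact $\Q$-factors, and let $X$ be its
symmetric space. Let $\Gamma$ be the group $G(\Q)\cap G(\R)^+$, or more generally any
subgroup of it containing the image of the rational points of the simply connected cover.
We call $(G,\Gamma)$ a Hecke datum. The group $\Gamma$ is dense in the connected isometry
group of $X$, and its orbits are the Hecke orbits. For a $2$-cocycle $\Omega$ of $\Gamma$
with values in the circle, we write $\Mc(\Gamma,\Omega)=L^\infty(X)\rtimes_\Omega\Gamma$.

\begin{mainthm}\label{thmA}
Let $(G,\Gamma)$ and $(G',\Gamma')$ be Hecke data, and let
$\Theta:\Mc(\Gamma',\Omega')\to\Mc(\Gamma,\Omega)$ be an isomorphism of von Neumann algebras.
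Then there are an isomorphism $\delta:G\to G'$ of algebraic groups over $\Q$, with
$\delta(\Gamma)=\Gamma'$, and a unitary $w\in\Mc(\Gamma,\Omega)$ such that
$$w\,\Theta(a)\,w^*=a\circ j\qquad\text{for all }a\in L^\infty(X'),$$
where $j:X\to X'$ is the isometry induced by $\delta$. In particular, $\Theta$ preserves the
traces defined by the Riemannian volumes.
\end{mainthm}

We apply this to admissible BCM pairs (Definition \ref{admissible}). They include the
modular, Hilbert modular, Siegel and quaternionic pairs at sufficiently small level.

\begin{mainthm}\label{thmB}
Consider two admissible BCM pairs. Suppose that some extremal tracial states of their
C*-algebras generate isomorphic von Neumann algebras. This holds in particular if the
C*-algebras are isomorphic. Then:
\begin{enumerate}
\item the two adjoint groups are isomorphic over $\Q$;
\item any two connected components of the two Shimura varieties have a common finite
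Riemannian covering;
\item the two Shimura varieties have the same volume.
\end{enumerate}
\end{mainthm}

The definition of $\Ac$ does not involve the complex structure, so it is the Riemannian
structure that one should expect to recover.

Theorem \ref{thmA} has the following precursors. Ozawa and Popa \cite{OP} introduced weakly
compact Cartan subalgebras. Boutonnet, Ioana and Peterson \cite{BIP} proved that these are
unique in crossed products by probability measure preserving actions of properly proximal
groups, a class containing the lattices of semisimple Lie groups. Ioana \cite{Io} proved
orbit equivalence rigidity for dense subgroups of Lie groups acting on homogeneous spaces.
The closest result that we know is due to Drimbe and Vaes \cite{DV}. They prove
W*-superrigidity for the action on the hyperbolic plane of $\mathrm{PSL}_2(\Z[S^{-1}])$, for
suitable finite sets of primes $S$. Their conclusion is stronger than ours, since we only
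compare Hecke data with one another. Our theorem, on the other hand, holds in every rank and
with all primes inverted, as BCM systems require.

We use several ideas from these works. The treatment of one prime in Subsection
\ref{oneprime} adapts the boundary argument of \cite{BIP}. The orbit equivalence statement
of Section \ref{group} is of the type proved in \cite{Io}, and our proof starts from Ioana's
idea. The main new step is the passage from finitely many primes to all of them, in
Subsections \ref{central} and \ref{allprimes}. It is a spectral gap argument in the spirit
of Popa \cite{P3}.

\section{The Connes-Marcolli system at infinite temperature}

We begin with an informal look at the modular case, where all the difficulties are already
visible.

The unit space of the Connes-Marcolli system consists of pairs $(\rho,y)$, with
$\rho\in\mathrm{M}_2(\widehat\Z)$ and $y$ in the modular tower. Multiplication by an integer
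$n$ identifies the whole space with the part where $n$ divides $\rho$. A trace gives the same
weight to both, so it lives on $\rho=0$. What remains there is a modular curve with its Hecke
correspondences, that is, with the relation of isogeny between elliptic curves. The centre
$\Q^\times$ acts by scalars in a factor representation. We obtain a corner of
$$L^\infty(\mathbb H)\rtimes\PGL_2(\Q)^+,$$
possibly twisted by a cocycle.

An element of this algebra has a Fourier expansion $\sum_\gamma a_\gamma u_\gamma$. Suppose
that the same factor arises from a second Shimura variety, and let $B$ be the algebra of
functions on that variety. To compare $B$ with $L^\infty(\mathbb H)$, one has to show that
the Fourier expansions of the unitaries of $B$ do not escape to infinity. After cutting down
to a bounded part of $\mathbb H$, the matrices $\gamma$ can escape in two ways:
\begin{itemize}
\item their denominators can contain higher and higher powers of one prime $p$;
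\item their denominators can contain larger and larger primes.
\end{itemize}
The first would produce an invariant measure on $\Pb^1(\Q_p)$. The second cannot be detected
in any fixed $\PGL_2(\Q_p)$. To exclude it, we use the projection onto the matrices that are
integral at a given finite set of large primes. This projection almost commutes with any
prescribed finite subset of the factor, and we will deduce that it almost commutes with all
the unitaries of $B$ at once.

\section{Background material}

\subsection{BCM systems}

We follow \cite{HP}, with Shimura data in the sense of Deligne \cite{De}. A BCM pair
$(\Dc,\Lc)$ consists of a Shimura datum $(\bG,\bX)$, a faithful representation $V$ of $\bG$,
a monoid $\bM\subset\End(V)$ with unit group $\bG$, a lattice in $V$, a compact open subgroup
$K\subset\bG(\A_f)$, and a compact open subsemigroup $K_\bM\subset\bM(\A_f)$ that contains
$K$ and preserves the completed lattice. The group $\bG(\A_f)$ acts partially on
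$$\bY=K_\bM\times\Sh(\bG,\bX),\qquad g(\rho,[z,l])=(g\rho,[z,lg^{-1}]).$$
Let $\Hc$ be the space of compactly supported continuous functions on
$\{(g,y)\in\bG(\A_f)\times\bY\mid gy\in\bY\}$ such that $f(k_1gk_2^{-1},k_2y)=f(g,y)$ for
$k_1,k_2\in K$. It is a $*$-algebra for
$$(f_1*f_2)(g,y)=\sum_{h\in K\backslash\bG(\A_f),\ hy\in\bY}f_1(gh^{-1},hy)f_2(h,y),
\qquad f^*(g,y)=\overline{f(g^{-1},gy)}.$$
For $y\in\bY$, the kernel $f(gh^{-1},hy)$ defines a representation $\pi_y$ of $\Hc$ on
$\ell^2(K\backslash\{g\mid gy\in\bY\})$. The \emph{BCM C*-algebra} $\Ac(\Dc,\Lc)$ is the
completion of $\Hc$ for the norm $\sup_y\|\pi_y(f)\|$.

\begin{definition}\label{admissible}
A BCM pair is \emph{admissible} if:
\begin{enumerate}
\item $\bG$ is not a torus;
\item $\bG$ contains the homotheties of $V$, and $0\in K_\bM$;
\item for every $g\in\bG(\A_f)$, the image of $\bG(\Q)\cap gKg^{-1}$ in
$\bG^{\mathrm{ad}}(\Q)$ is torsion free.
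\end{enumerate}
\end{definition}

The third condition holds for all sufficiently small $K$. We do not assume that the datum is
classical in the sense of \cite{HP}.

\subsection{Von Neumann algebras}

Let $(M,\tau)$ be a separable $\mathrm{II}_1$ factor. For $x\in M$, we write $\hat x$ for the
corresponding vector of $L^2(M)$, and $x^r=Jx^*J$ for right multiplication by $x$. For a
subalgebra $B$, we write $U(B)$ for its unitary group and $N(B)$ for its unitary normalizer
in $M$. A \emph{Cartan subalgebra} is a maximal abelian subalgebra $B$ such that $N(B)$
generates $M$.

For a von Neumann subalgebra $Q\subset M$, let $E_Q$ be the conditional expectation onto $Q$
and $e_Q$ the projection onto $L^2(Q)$. The basic construction $\langle M,e_Q\rangle=(JQJ)'$
has a semifinite trace $\Tr$, and
\begin{equation}\label{basic}
e_Qxe_Q=E_Q(x)e_Q,\qquad \Tr(xe_Qy)=\tau(xy),\qquad \|Z\hat x\|^2=\Tr(Zxe_Qx^*Z^*)
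\end{equation}
for $x,y\in M$ and $Z\in\langle M,e_Q\rangle$.

\begin{theorem}[Popa; \cite{P1}, Theorem A.1, and \cite{P2}, Section 2]\label{popa}
Let $A$ and $B$ be Cartan subalgebras of $M$. Suppose that there are $x_1,\dots,x_n\in M$ and
$c>0$ such that $\sum_i\|E_A(x_ib)\|_2^2\ge c$ for all $b\in U(B)$. Then $A$ and $B$ are
unitarily conjugate.
\end{theorem}

We also use the following facts from \cite{FM}. A twisted crossed product by an essentially
free, ergodic, measure preserving action is a factor, in which the functions form a Cartan
subalgebra. The transformations induced by its normalizing unitaries are exactly the elements
of the \emph{full group}, that is, the automorphisms of the measure space given piecewise by
group elements. An isomorphism that matches two such Cartan subalgebras induces an orbit
equivalence.

\subsection{Algebraic groups}

We use weak and strong approximation for simply connected groups, and the finiteness of the
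volume of adelic quotients \cite{PR}. We also use Bruhat-Tits buildings \cite{Ti}. The only
input from automorphic forms is property $(\tau)$.

\begin{theorem}[Clozel \cite{Cl}]\label{clozel}
Let $G_1$ be a simply connected, absolutely almost simple group over a number field $F$, and
let $v$ be a place such that $G_1(F_v)$ is not compact. The representation of $G_1(F_v)$ on
the orthogonal complement of the constants in $L^2(G_1(F)\backslash G_1(\A_F))$ has no almost
invariant vectors.
\end{theorem}

\section{Hecke factors}

\subsection{Hecke data}\label{data}

\begin{definition}
A \emph{Hecke datum} is a pair $(G,\Gamma)$ of the following kind. The group $G$ is a
nontrivial connected semisimple adjoint $\Q$-group, none of whose $\Q$-simple factors has a
compact group of real points. The group $\Gamma$ is a subgroup of $G(\Q)\cap G(\R)^+$
containing the image of $\Gt(\Q)$, where $\Gt$ is the simply connected cover.
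\end{definition}

Let $X$ be the symmetric space of $G(\R)$ and $H$ the image of $G(\R)^+$ in its isometry
group. Thus $H$ is the product of the noncompact simple factors of $G(\R)^+$, and it has
trivial centre. We give $X$ the metric defined by the Killing form of $\hf=\Lie(H)$.

Fix a lattice in $\gf=\Lie(G)$, and let $K_p\subset G(\Q_p)$ be the stabilizer of its
completion at $p$. For a finite set of primes $T$, put $G(\Q_T)=\prod_{p\in T}G(\Q_p)$ and
$$\Gamma_T=\{\gamma\in\Gamma\mid\gamma\in K_p\text{ for all }p\in T\}.$$

\begin{lemma}\label{facts}
\begin{enumerate}
\item The group $\Gamma$ embeds in $H$ and acts essentially freely on $X$.
\item For every compact open subgroup $U\subset G(\Q_T)$, the group $\Gamma\cap U$ is dense
in $H$. Hence it acts ergodically on $X$.
\item There is a finite set of primes $S_0$ such that, if $T\cap S_0=\emptyset$, then
$\Gamma_T$ has infinite index in every strictly larger subgroup of $\Gamma$.
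\item If $Y\subset X$ is bounded and $C\subset G(\A_f)$ is compact, then only finitely many
$\gamma\in\Gamma\cap C$ satisfy $\gamma Y\cap Y\ne\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\Q$-simple factor has the form $\Res_{F/\Q}G_1$, and $G_1(F)$ embeds in a noncompact
group $G_1(F_v)$ with $v$ archimedean. Since a nontrivial isometry has a null set of fixed
points, we get (1). Assertion (2) is weak approximation for $\Gt$, as $\Gt(\R)$ maps onto $H$.

For $p$ outside a finite set $S_0$, the groups $G$ and $\Gt$ are reductive over $\Z_p$ and
$K_p=G(\Z_p)$. The group $\Gt(\Z_p)$ then fixes exactly one point of the building, and the
stabilizer of this point in $G(\Q_p)$ is $K_p$. For $p\in T$, weak approximation shows that
the closure of $\Gamma_T$ in $G(\Q_p)$ contains the image of $\Gt(\Z_p)$. A group containing
$\Gamma_T$ with finite index is bounded in $G(\Q_p)$, so it fixes a point of the building,
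which must be the point above. This proves (3). Finally, (4) holds because $G(\Q)$ is discrete
in $G(\A)$ and $G(\R)$ acts properly on $X$.
\end{proof}

\begin{definition}
The \emph{Hecke factor} of $(G,\Gamma)$ and a $2$-cocycle $\Omega$ is the $\mathrm{II}_\infty$
factor $\Mc=\Mc(\Gamma,\Omega)$. It is generated by $L^\infty(X)$ and by unitaries $u_\gamma$
that implement the action and satisfy
$u_\gamma u_\lambda=\Omega(\gamma,\lambda)u_{\gamma\lambda}$. Its trace is normalized by the
volume of $X$. For $t>0$, we write $M_t(\Gamma,\Omega)$ for its corner by a projection of
trace $t$.
\end{definition}

Fix a ball $Y\subset X$, with normalized measure $\mu$, and let $\Rc$ be the orbit relation of
$\Gamma$ restricted to $Y$. We put
$$e=1_Y,\qquad M=e\Mc e,\qquad A=L^\infty(Y),\qquad v_\gamma=eu_\gamma e.$$
The span $M_0$ of the spaces $Av_\gamma$ is a weakly dense $*$-subalgebra of $M$, and
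$L^2(M)=\bigoplus_\gamma L^2(Y\cap\gamma Y)u_\gamma$. For $f\in\ell^\infty(\Gamma)$, let $m_f$
be the operator that multiplies the summand of index $\gamma$ by $f(\gamma)$. For
$C\subset\Gamma$, put $P_C=m_{1_C}$. These operators commute with $A$ and $A^r$, and
\begin{equation}\label{covariance}
v_\lambda\,m_f=m_{f(\lambda^{-1}\,\cdot\,)}\,v_\lambda,\qquad
v_\lambda^r\,m_f=m_{f(\,\cdot\,\lambda^{-1})}\,v_\lambda^r.
\end{equation}

Let $\Mc_T\subset\Mc$ be the crossed product by $\Gamma_T$. We put $M_T=e\Mc_Te$,
$E_T=E_{M_T}$ and $e_T=e_{M_T}=P_{\Gamma_T}$. By Lemma \ref{facts}, $\Mc_T$ is a factor and
$M_T'\cap M=\C$. For $\gamma\in\Gamma$, choose a partial isometry $s\in\Mc_T$ with $s^*s=e$ and
$ss^*=1_{\gamma^{-1}Y}$. Then $x_\gamma=u_\gamma s$ is a unitary of $M$, and
\begin{equation}\label{cosets}
P_{\gamma\Gamma_T}=x_\gamma e_Tx_\gamma^*.
\end{equation}
In particular, $P_{\gamma\Gamma_T}$ belongs to $\langle M,e_T\rangle$ and has trace $1$.

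\subsection{Absence of invariant measures}

The following lemma is a form of Furstenberg's lemma, and it will be used twice.

\begin{lemma}\label{furstenberg}
Let $W$ be a finite-dimensional algebraic representation of $G$ over $\Q_p$. Let
$Z\subset\Pb(W)$ be a closed $G(\Q_p)$-invariant subset in which no point is fixed by all the
one-parameter unipotent subgroups of $G(\Q_p)$. Let $L:A\times C(Z)\to\C$ be a bilinear form
such that:
\begin{enumerate}
\item $0\le L(a,f)\le\tau(a)\|f\|_\infty$ for $a,f\ge0$;
\item $L(\lambda\cdot a,\lambda\cdot f)=L(a,f)$ whenever $\lambda\in\Gamma$ and $a$ is
supported in $Y\cap\lambda^{-1}Y$.
\end{enumerate}
Then $L=0$.
\end{lemma}
\begin{proof}
By (1), we have $L(a,f)=\int a(y)\,\nu_y(f)\,d\mu(y)$ for a measurable family of positive
measures $\nu_y$ on $Z$, of mass at most $1$. By (2), $\nu_{\lambda y}=\lambda\nu_y$ for almost
every $y\in Y\cap\lambda^{-1}Y$. The family therefore extends to a $\Gamma$-equivariant family
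indexed by $X$. Its mass is constant, by ergodicity.

Fix $x_0\in X$. For $g\in\Gt(\A)$, the measure $g_p^{-1}\nu_{g_\infty x_0}$ depends only on the
class of $g$ in $\Gt(\Q)\backslash\Gt(\A)$. Integrating over this space of finite volume, we
get a finite $\Gt(\Q_p)$-invariant measure $\nu$ on $Z$, which is nonzero if $L\ne0$.

Let $u(s)=\exp(sN)$ be a one-parameter unipotent subgroup. It lifts to $\Gt(\Q_p)$. For every
$z\in Z$, the point $u(s)z$ converges, as $|s|_p\to\infty$, to a point fixed by this subgroup.
By invariance and dominated convergence, the support of $\nu$ consists of such fixed points.
This holds for every $u$, so $\nu=0$.
\end{proof}

\subsection{Almost central vectors}\label{central}

Let $\Hs$ be a separable Hilbert $M$-bimodule. A vector $\xi$ is \emph{$A$-central} if
$a\xi=\xi a$ for all $a\in A$. A vector $\eta$ is \emph{tracial} if
$\langle x\eta,\eta\rangle=\langle\eta x,\eta\rangle=\tau(x)$ for all $x\in M$.

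\begin{definition}
The bimodule $\Hs$ is \emph{discrete over $A$} if the vectors $u\xi$, with $u\in N(A)$ and
$\xi$ an $A$-central vector, span a dense subspace.
\end{definition}

\begin{prop}\label{gap}
For every $\epsilon>0$, there are a finite set $F\subset N(A)$ and a number $\epsilon'>0$ with
the following property. Let $\Hs$ be discrete over $A$, and let $\eta\in\Hs$ be a tracial
vector with $\|u\eta-\eta u\|<\epsilon'$ for all $u\in F$. Then
$\|a\eta-\eta a\|\le2\epsilon$ for all $a\in U(A)$.
\end{prop}
\begin{proof}
\emph{Spectral measures.} The two actions of $A$ on $\Hs$ define a projection-valued measure
$\bE$ on $Y\times Y$, with $\bE(C\times C')\xi=1_C\xi1_{C'}$. If $\Delta$ is the diagonal, the
range of $\bE(\Delta)$ is the space of $A$-central vectors. Let $u\in N(A)$ induce the
transformation $t$. Left multiplication by $u$ transports $\bE$ by $t\times\mathrm{id}$, and
conjugation by $u$ transports it by $t\times t$. Since $\Hs$ is discrete, $\bE$ is carried by
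$\Rc$. It is therefore enough to obtain $\|\bE(\Rc\setminus\Delta)\eta\|\le\epsilon$.

Suppose that no pair $(F,\epsilon')$ guarantees this. We then find tracial vectors $\eta_n$ in
discrete bimodules, with $\|\bE(\Rc\setminus\Delta)\eta_n\|>\epsilon$, such that
$\|u\eta_n-\eta_nu\|\to0$ for all $u$ in a countable $\|\cdot\|_2$-dense subset of $N(A)$. As
the $\eta_n$ are tracial, this convergence holds for every $u\in N(A)$. The measures
$\nu_n(\,\cdot\,)=\|\bE(\,\cdot\setminus\Delta)\eta_n\|^2$ on $\Rc\setminus\Delta$ have mass at
least $\epsilon^2$, and their marginals are bounded by $\mu$. Moreover,
\begin{equation}\label{mean}
\|(t\times t)_*\nu_n-\nu_n\|\to0,\qquad \nu_n\big((Y\setminus C)\times C\big)\to0
\end{equation}
for every $t$ in the full group of $\Rc$ and every Borel set $C\subset Y$. The second limit
comes from the unitary $u=2\cdot1_C-1$.

\emph{An invariant form.} Choose a prime $p$ at which $G$ is split. Let
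$Z\subset\Pb(\End(\gf\otimes\Q_p))$ be the closure of the set of points $[\Ad(g)-1]$, for
$1\ne g\in G(\Q_p)$. The group $G(\Q_p)$ acts on $Z$ by conjugation. Write the points of
$\Rc\setminus\Delta$ as $(\gamma y,y)$ with $\gamma\ne1$, and take a limit along a free
ultrafilter:
$$L(a,f)=\lim_n\int a(y)\,f([\Ad(\gamma)-1])\,d\nu_n(\gamma y,y).$$
This form satisfies condition (1) of Lemma \ref{furstenberg}, and $L(1,1)\ge\epsilon^2$.

Let $\lambda\in\Gamma$ and $C\subset Y\cap\lambda^{-1}Y$. Choose $t$ in the full group that
agrees with $\lambda$ on $C$. On $C\times C$, the map $t\times t$ replaces $y$ by $\lambda y$
and $\gamma$ by $\lambda\gamma\lambda^{-1}$. By \eqref{mean}, we get
$L(1_{\lambda C},\lambda\cdot f)=L(1_C,f)$, which gives condition (2). Lemma \ref{furstenberg}
now shows that some point $[c]\in Z$ is fixed by all one-parameter unipotent subgroups.

\emph{There is no such point.} These subgroups fix the vector $c$ itself, and they generate a
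Zariski dense subgroup of $G$. So $c$ acts as a scalar on each simple ideal of
$\gf\otimes\Q_p$. Choose an ideal on which this scalar is nonzero. After rescaling, we find
automorphisms $g_n$ of this simple Lie algebra, of determinant $1$, and scalars $s_n$, such
that
$$s_n^{-1}(g_n-1)\to\mathrm{id}.$$
We may assume that $s_n$ converges in $\Pb^1(\Q_p)$. If $s_n\to0$, the limit $\mathrm{id}$ is a
derivation. If $s_n\to s\ne0,\infty$, then $(1+s)\,\mathrm{id}$ is an automorphism of the Lie
algebra. If $s_n\to\infty$, then $s_n^{-1}g_n\to\mathrm{id}$ while $\det(s_n^{-1}g_n)\to0$. All
three cases are impossible.
\end{proof}

\section{Recovering the algebra of functions}\label{cartan}

In this section, $(G',\Gamma')$ is a second Hecke datum, $Y'\subset X'$ is a ball with
normalized measure $\mu'$, and we are given an identification
$$M=1_{Y'}\,\Mc(\Gamma',\Omega')\,1_{Y'}.$$
We write $B=L^\infty(Y')\subset M$ for the second Cartan subalgebra. The operators $m_f$, $P_C$
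and $e_T$ always refer to $\Gamma$. Our aim is to show that $B$ is unitarily conjugate to $A$.

\subsection{A state attached to the second metric}

Since $\Gamma'$ acts by isometries, $B$ is weakly compact in the sense of \cite{OP}. We need
this in the following form. For a unitary $u\in M$, write $\Ad(u)=u\,(u^*)^r$.

\begin{lemma}\label{state}
There is a state $\varphi$ on $\Bc(L^2(M))$ such that, for all $Z\in\Bc(L^2(M))$:
\begin{enumerate}
\item $\varphi(x)=\varphi(x^r)=\tau(x)$ for $x\in M$;
\item $\varphi(bZb^*)=\varphi(Z)$ for $b\in U(B)$;
\item $\varphi(\Ad(u)\,Z\,\Ad(u)^*)=\varphi(Z)$ for $u\in N(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\mu'$ to a multiple of the volume of $X'$, and let $c_n$ be the measure of a ball of
radius $1/n$. Consider the vector
$$\xi_n(x,y)=c_n^{-1/2}\,1_{\{d(x,y)<1/n\}}$$
of $L^2(Y'\times Y')=L^2(B)\otimes L^2(B)\subset L^2(M)\otimes L^2(B)$. We let $\varphi$ be a
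weak limit point of the functionals $Z\mapsto\langle(Z\otimes1)\xi_n,\xi_n\rangle$.

The marginals of $|\xi_n|^2$ have densities bounded by $1$ and tending to $1$ almost
everywhere. The compressions of $x$ and $x^r$ to $L^2(B)$ both equal $E_B(x)$. This gives (1).

By the Lebesgue density theorem, $\int_{C\times C}|\xi_n|^2\to\mu'(C)$ for every Borel set
$C\subset Y'$. Hence, for every countable Borel partition $(C_i)$ of $Y'$, the mass of
$|\xi_n|^2$ outside $\bigcup_iC_i\times C_i$ tends to $0$. It follows that
$(b\otimes\bar b)\xi_n-\xi_n\to0$ for every simple function $b\in U(B)$, and then for every
$b\in U(B)$ by uniform approximation. This gives (2).

For $u\in N(B)$, the operator $\Ad(u)$ acts on $L^2(B)$ through a measure preserving
transformation that is isometric on each piece of some countable partition. So
$(\Ad(u)\otimes\Ad(u))\xi_n-\xi_n\to0$, which gives (3).
\end{proof}

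\subsection{Finitely many primes}\label{oneprime}

\begin{prop}\label{tight}
For every prime $p$ and every $\epsilon>0$, there is a compact set $C\subset G(\Q_p)$ such that
$\varphi(P_{\Gamma\cap C})>1-\epsilon$.
\end{prop}
\begin{proof}
\emph{Reduction to a Grassmannian.} It is enough to bound the component of $\gamma$ in each
$\Q_p$-simple factor $G_1$ of $G$ such that $G_1(\Q_p)$ is not compact. Let $W=\Lie(G_1)$, and
fix a basis $w_1,\dots,w_d$ of $W$. Write the action of $\gamma$ on $W$ as
$\kappa\,\mathrm{diag}(t_1,\dots,t_d)\,\kappa'$, with $\kappa,\kappa'\in\GL_d(\Z_p)$ and
$|t_1|\ge\dots\ge|t_d|$. We have $|t_1\cdots t_d|=1$. So $\gamma$ stays bounded in $G_1(\Q_p)$
when all the ratios $|t_k/t_{k+1}|$ stay bounded.

Fix $k$ with $1\le k<d$, let $Z\subset\Pb(\bigwedge^kW)$ be the Grassmannian of $k$-planes, and
put
$$\alpha(\gamma)=\log|t_k/t_{k+1}|,\qquad
\ell(\gamma)=\kappa\,\langle w_1,\dots,w_k\rangle\in Z,\qquad P_R=P_{\{\alpha\ge R\}}.$$
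We have to show that $\varphi(P_R)\to0$ as $R\to\infty$. No point of $Z$ is fixed by all
unipotent subgroups, since such a point would be a proper nonzero ideal of $W$.

We have $|t_1\cdots t_i|=\|\bigwedge^i\gamma\|$. Moreover, the operator
$(t_1\cdots t_k)^{-1}\bigwedge^k\gamma$ lies within $e^{-\alpha(\gamma)}$ of an operator of
rank one and norm one with image $\bigwedge^k\ell(\gamma)$. For fixed
$\lambda,\lambda'\in\Gamma$, it follows that
\begin{equation}\label{boundary}
\begin{gathered}
\alpha(\lambda\gamma\lambda')-\alpha(\gamma)\ \text{ is bounded},\\
\mathrm{dist}\big(\ell(\lambda\gamma\lambda'),\lambda\ell(\gamma)\big)\to0
\quad\text{as }\alpha(\gamma)\to\infty.
\end{gathered}
\end{equation}

\emph{Operators at infinity.} Let $(\pi,\Hs,\xi)$ be the GNS triple of $\varphi$, and let $q$ be
the strong limit of the decreasing projections $\pi(P_R)$. By \eqref{covariance} and the first
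part of \eqref{boundary}, $q$ commutes with $\pi(M_0)$ and $\pi(M_0^r)$. It also commutes with
every $\pi(m_g)$, and $q\pi(m_g)=0$ if $g(\gamma)\to0$ as $\alpha(\gamma)\to\infty$. For
$f\in C(Z)$, put $\Psi(f)=q\,\pi(m_{f\circ\ell})$. By the second part of \eqref{boundary},
$\Psi(f)$ commutes with $\pi(M_0^r)$ and $\pi(A)$, and
$\pi(v_\lambda)\Psi(f)=\Psi(\lambda\cdot f)\pi(v_\lambda)$.

Let $\Hs_0$ be the closed span of $\pi(M)\pi(M^r)\xi$. It is invariant under $\pi(M)$ and
$\pi(M^r)$. By Lemma \ref{state} (1), the norms of $\pi(x\,x_1y_1^r)\xi$ and
$\pi(x^r\,x_1y_1^r)\xi$ are at most $\|x\|_2\|x_1\|\|y_1\|$. So both actions are normal on
$\Hs_0$, and from now on we omit $\pi$ from the notation for them. Let $\Phi(f)$ be the
compression of $\Psi(f)$ to $\Hs_0$. It commutes with $M_0^r$, and therefore with $M^r$. It
also commutes with $A$, and
\begin{equation}\label{equiv}
v_\lambda\Phi(f)=\Phi(\lambda\cdot f)v_\lambda.
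\end{equation}

\emph{An invariant form.} Let $\omega$ be the vector state of $\xi$ on $\Bc(\Hs_0)$. For
$x,y\in M$, we have
$$\omega(x\Phi(f)y)=\lim_{R\to\infty}\varphi(x\,P_R\,m_{f\circ\ell}\,y).$$
Let $u\in N(B)$. Apply Lemma \ref{state} (3) to the operator inside $\varphi$, and let $R$ tend
to infinity. Since $u^r$ commutes with $x\Phi(f)y$, we obtain
$\omega(u\,x\Phi(f)y\,u^*)=\omega(x\Phi(f)y)$. Thus $\omega(uS)=\omega(Su)$ for every operator
$S$ in $M\Phi(f)M$. The span of $N(B)$ is $\|\cdot\|_2$-dense in $M$, and both $|\omega(xS)|$
and $|\omega(Sx)|$ are at most $\|x\|_2\|S\|$. Therefore
$$\omega(xS)=\omega(Sx)\qquad\text{for all }x\in M\text{ and }S\in M\Phi(f)M.$$

Put $L(a,f)=\omega(a\Phi(f))$. This form satisfies condition (1) of Lemma \ref{furstenberg}. If
$a$ is supported in $Y\cap\lambda^{-1}Y$, then \eqref{equiv} gives
$$L(\lambda\cdot a,\lambda\cdot f)=\omega(v_\lambda\,a\Phi(f)\,v_\lambda^*)
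=\omega(v_\lambda^*v_\lambda\,a\Phi(f))=L(a,f).$$
So $L=0$. Since $L(1,1)=\lim_R\varphi(P_R)$, the proof is complete.
\end{proof}

\begin{prop}\label{finite}
For every finite set of primes $T$, the algebra $B'\cap\langle M,e_T\rangle$ contains an
increasing sequence of projections $q_n$ of finite trace that converges strongly to $1$.
\end{prop}
\begin{proof}
A compact subset of $G(\Q_T)$ meets finitely many cosets of $\prod_{p\in T}K_p$. By Proposition
\ref{tight} and \eqref{cosets}, there is therefore a unitary $x\in M$ such that the projection
$f=xe_Tx^*$ satisfies $\varphi(f)>0$.

Suppose that $L^2(\langle M,e_T\rangle,\Tr)$ has no nonzero $B$-central vector. The vector of
minimal norm in the closed convex hull of $\{bfb^*\mid b\in U(B)\}$ is $B$-central, so it is
$0$. By \eqref{basic},
$$\Tr(bfb^*\,b'fb'^*)=\|E_T(x^*b^*b'x)\|_2^2\ge0.$$
Given $N$ and $\epsilon$, we can thus choose $b_1,\dots,b_N\in U(B)$ one after the other so
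that $\|E_T(x^*b_i^*b_jx)\|_2<\epsilon$ for $i\ne j$. Put $f_i=b_ifb_i^*$. Then
$$f_if_j=b_ix\,E_T(x^*b_i^*b_jx)\cdot e_Tx^*b_j^*.$$
Lemma \ref{state} (1) and the Cauchy-Schwarz inequality give $|\varphi(f_if_j)|<\epsilon$ for
$i\ne j$. By Lemma \ref{state} (2),
$$\varphi(f)^2=\varphi\Big(\frac1N\sum_if_i\Big)^2
\le\varphi\Big(\Big(\frac1N\sum_if_i\Big)^2\Big)\le\frac1N+\epsilon.$$
This contradicts $\varphi(f)>0$.

So there is a nonzero $B$-central vector. A suitable spectral projection of its absolute value
is a nonzero projection of finite trace in $B'\cap\langle M,e_T\rangle$. The supremum of all
such projections commutes with $N(B)$. It therefore lies in
$M'\cap\langle M,e_T\rangle=J(M\cap M_T')J=\C$, and it equals $1$. Finite suprema of
projections of finite trace have finite trace, so the result follows by separability.
\end{proof}

\begin{cor}\label{bounded}
For every finite set of primes $T$ and every $\epsilon>0$, there is a finite union $C$ of
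cosets $\gamma\Gamma_T$ such that $\|(1-P_C)\hat b\|\le2\epsilon$ for all $b\in U(B)$.
\end{cor}
\begin{proof}
Choose $q=q_n$ with $\|q\hat1-\hat1\|\le\epsilon$. Since $q$ commutes with $B$, we have
$\|q\hat b-\hat b\|\le\epsilon$ for all $b\in U(B)$. By \eqref{basic},
$\|(1-P_C)q\hat b\|^2\le\Tr((1-P_C)q)$. The right side does not depend on $b$, and it tends to
$0$ as $C$ increases to $\Gamma$.
\end{proof}

\subsection{All primes}\label{allprimes}

The set $C$ of Corollary \ref{bounded} depends on $T$ in a way that we do not control. We will
get a uniform statement from Proposition \ref{gap}, applied to the \emph{second} Hecke datum.
For this we need a bimodule that is discrete over $B$.

\begin{lemma}\label{discrete}
If $T\cap S_0=\emptyset$, then $e_T$ belongs to a sub-bimodule of
$L^2(\langle M,e_T\rangle,\Tr)$ that is discrete over $B$.
\end{lemma}
\begin{proof}
Let $\Nc_0$ be the span of the operators $uk$, where $u\in N(B)$ and
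$k\in B'\cap\langle M,e_T\rangle$ satisfies $\Tr(k^*k)<\infty$. It is a $*$-algebra, stable
under left and right multiplication by $N(B)$. Its closure $\Hs$ in
$L^2(\langle M,e_T\rangle,\Tr)$ is thus an $M$-bimodule, discrete over $B$.

Let $\Nc$ be the weak closure of $\Nc_0$. Since $\Nc_0$ contains the projections $q_n$ of
Proposition \ref{finite}, $\Nc$ is a von Neumann algebra containing $M$, on which $\Tr$ is
semifinite. Every $y\in\Nc$ with $\Tr(y^*y)<\infty$ lies in $\Hs$. Indeed, $yq_n\to y$ in
$L^2$, and $yq_n\in\Hs$ by Kaplansky's density theorem. It remains to show that $e_T\in\Nc$.

Put $Q=J\Nc'J$. Then $M_T\subset Q\subset M$ and $\Nc=\langle M,e_Q\rangle$. Since
$M_T'\cap M=\C$, the algebras $Q$ and $\Nc$ are factors. The restriction of $\Tr$ to $\Nc$ is
therefore a multiple of the canonical trace of $\langle M,e_Q\rangle$, and
\begin{equation}\label{index}
\Tr(e_Q)<\infty.
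\end{equation}

Since $e$ is a nonzero projection of the factor $\Mc_T$, we have $Q=e\mathcal Qe$ for a von
Neumann algebra $\mathcal Q$ between $\Mc_T$ and $\Mc$. The space $L^2(\mathcal Q)$ is an
$L^\infty(X)$-bimodule and the action of $\Gamma$ is essentially free. Hence
$L^2(\mathcal Q)=\bigoplus_\gamma u_\gamma L^2(X_\gamma)$ for certain Borel sets
$X_\gamma\subset X$. This space is also stable under left and right multiplication by
$\Gamma_T$, so $X_\gamma$ is invariant under $\Gamma_T\cap\gamma^{-1}\Gamma_T\gamma$. By Lemma
\ref{facts} (2), each $X_\gamma$ is null or conull.

It follows that $e_Q=P_\Lambda$, where $\Lambda=\{\gamma\mid u_\gamma\in\mathcal Q\}$ is a
subgroup containing $\Gamma_T$. By \eqref{cosets} and \eqref{index}, we have
$[\Lambda:\Gamma_T]=\Tr(e_Q)<\infty$. Lemma \ref{facts} (3) gives $\Lambda=\Gamma_T$, and so
$e_T=e_Q\in\Nc$.
\end{proof}

For a finite set of primes $S$, let $\Gamma^S$ be the group of elements of $\Gamma$ that lie in
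$K_p$ for every $p\notin S$.

\begin{prop}\label{tail}
For every $\epsilon>0$, there is a finite set of primes $S$ such that
$\|(1-P_{\Gamma^S})\hat b\|\le2\epsilon$ for all $b\in U(B)$.
\end{prop}
\begin{proof}
Let $F\subset N(B)$ and $\epsilon'$ be given by Proposition \ref{gap} for the pair
$B\subset M$. The vector $e_T$ is tracial. For every unitary $u\in M$, \eqref{basic} gives
\begin{equation}\label{commutator}
\|ue_T-e_Tu\|_{2,\Tr}^2=2-2\|E_T(u)\|_2^2=2\|(1-P_{\Gamma_T})\hat u\|^2.
\end{equation}
The groups $\Gamma^S$ increase to $\Gamma$. Choose $S\supset S_0$ such that
$\|(1-P_{\Gamma^S})\hat u\|<\epsilon'/2$ for all $u\in F$.

Let $T$ be any finite set of primes disjoint from $S$. Then $\Gamma_T\supset\Gamma^S$, so
\eqref{commutator} gives $\|ue_T-e_Tu\|_{2,\Tr}<\epsilon'$ for $u\in F$. By Lemma
\ref{discrete}, Proposition \ref{gap} applies to $\eta=e_T$. Using \eqref{commutator} again, we
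get $\|(1-P_{\Gamma_T})\hat b\|\le2\epsilon$ for all $b\in U(B)$. As $T$ increases to the
complement of $S$, the groups $\Gamma_T$ decrease to $\Gamma^S$, and the result follows.
\end{proof}

\begin{theorem}\label{unique}
The Cartan subalgebras $A$ and $B$ are unitarily conjugate in $M$.
\end{theorem}
\begin{proof}
Take $\epsilon=1/8$. Let $S$ be given by Proposition \ref{tail}, and let $C$ be given by
Corollary \ref{bounded} for $T=S$. The projections $P_C$ and $P_{\Gamma^S}$ commute, so
$\|P_{C\cap\Gamma^S}\hat b\|\ge1/2$ for all $b\in U(B)$. The set $C\cap\Gamma^S$ is relatively
compact in $G(\A_f)$. By Lemma \ref{facts} (4), only finitely many of its elements
$\gamma_1,\dots,\gamma_n$ satisfy $v_{\gamma_i}\ne0$. Therefore
$$\sum_{i=1}^n\|E_A(v_{\gamma_i}^*b)\|_2^2=\|P_{C\cap\Gamma^S}\hat b\|^2\ge\frac14
\qquad\text{for all }b\in U(B).$$
We conclude by Theorem \ref{popa}.
\end{proof}

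\section{Recovering the algebraic group}\label{group}

\subsection{Expansion}

\begin{lemma}\label{expansion}
Let $(G,\Gamma)$ be a Hecke datum. There are a Borel set $D\subset H$ of finite Haar measure,
normalized so that $|D|=1$, an absolutely continuous probability measure $\bp$ on
$\{(\gamma,h)\in\Gamma\times D\mid\gamma h\in D\}$, and a constant $\kappa$, with the following
property. Every Borel map $\psi$ from $D$ to a standard Borel space has a fibre of measure at
least
$$1-\kappa\,\bp\{\psi(\gamma h)\ne\psi(h)\}.$$
\end{lemma}
\begin{proof}
Choose a prime $p$ at which $G$ is split, and a compact open subgroup
$\widetilde K=\prod_\ell\widetilde K_\ell$ of $\Gt(\A_f)$. Put
$\widetilde\Gamma_0=\Gt(\Q)\cap\widetilde K$. Strong approximation gives
$$\Gt(\Q)\backslash\Gt(\A)/\widetilde K=\widetilde\Gamma_0\backslash\Gt(\R).$$
Take a symmetric, $\widetilde K_p$-biinvariant probability measure on $\Gt(\Q_p)$ whose support
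is compact and generates the group. Convolution by this measure is a selfadjoint Hecke operator
$$(\mathsf Tf)(h)=\sum_{\gamma\in\widetilde\Gamma_0\backslash\Gt(\Q)}c_\gamma f(\gamma h),
\qquad c_\gamma\ge0,\quad\sum c_\gamma=1.$$
By Theorem \ref{clozel}, applied to each $\Q$-simple factor, there is $\lambda<1$ such that
$\langle\mathsf Tf,f\rangle\le\lambda\|f\|^2$ for every $f$ of mean zero.

The kernel of $\Gt(\R)\to H$ is compact. So the image $\Gamma_0$ of $\widetilde\Gamma_0$ is a
lattice in $H$, and $\mathsf T$ restricts to $L^2(\Gamma_0\backslash H)$. Let $D$ be a
fundamental domain for $\Gamma_0$. To define $\bp$, pick $h\in D$ uniformly, pick a coset with
the weights $c_\gamma$, and let $\gamma$ be the element of its image in $\Gamma$ such that
$\gamma h\in D$. For a Borel set $C\subset D$, we get
$$\bp\{h\in C,\ \gamma h\notin C\}=|C|-\langle\mathsf T1_C,1_C\rangle
\ge(1-\lambda)(|C|-|C|^2).$$
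If $\psi$ takes finitely many values, we sum this over its fibres $C_i$:
$$\bp\{\psi(\gamma h)\ne\psi(h)\}\ge(1-\lambda)\Big(1-\sum_i|C_i|^2\Big)
\ge(1-\lambda)\big(1-\max_i|C_i|\big).$$
The general case follows by composing $\psi$ with an increasing sequence of finite partitions
that separates points. We take $\kappa=(1-\lambda)^{-1}$.
\end{proof}

\subsection{Orbit equivalences}

\begin{prop}\label{OE}
Let $(G,\Gamma)$ and $(G',\Gamma')$ be Hecke data, and let $\theta:X\to X'$ be a nonsingular
isomorphism of measure spaces that maps $\Gamma$-orbits onto $\Gamma'$-orbits. Then there is an
isomorphism of Lie groups $\delta:H\to H'$ with $\delta(\Gamma)=\Gamma'$ such that
$\theta(x)\in\Gamma'j(x)$ almost everywhere, where $j:X\to X'$ is the $\delta$-equivariant
isometry.
\end{prop}
\begin{proof}
Fix $x_0\in X$, and write $\theta[h]=\theta(hx_0)$ for $h\in H$. Define
$c(\gamma,h)\in\Gamma'$ almost everywhere by $\theta[\gamma h]=c(\gamma,h)\theta[h]$. Put
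$k=\dim X'+1$ and $\epsilon=1/100$. For almost every $k$-tuple $(y_i)$ in $X'$, the vectors
$\exp_{y_1}^{-1}(y_i)$ with $i\ge2$ form a basis. Such a tuple has trivial stabilizer in $H'$.

\emph{Small configurations are almost constant.} Translations are continuous for convergence in
measure. So there is a neighbourhood $U$ of $1$ in $H$ such that, for all $g\in U$,
$$\bp\{c(\gamma,hg)\ne c(\gamma,h)\}<\frac{\epsilon}{2k\kappa},\qquad
|D\setminus Dg^{-1}|<\epsilon.$$
Let $n\le2k$ and $g_1,\dots,g_n\in U$. Let $\psi(h)$ be the $H'$-orbit of the tuple
$(\theta[hg_1],\dots,\theta[hg_n])$. The orbit space is standard, because the action is proper.
We have $\psi(\gamma h)=\psi(h)$ whenever all the $c(\gamma,hg_i)$ are equal. By Lemma
\ref{expansion}, $\psi$ is constant on a subset of $D$ of measure greater than $1-\epsilon$.

\emph{A local homomorphism.} Choose a symmetric neighbourhood $U_1$ of $1$ with
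$U_1^3\subset U$. By Fubini's theorem, there are $g_1,\dots,g_k\in U_1$ such that the tuple
$\Xi(h)=(\theta[hg_i])_i$ has trivial stabilizer for almost every $h$. By the previous step,
there are a tuple $\xi=(\xi_i)$ with trivial stabilizer, a set $E\subset D$ with
$|E|>1-\epsilon$, and a Borel map $\iota:E\to H'$ such that
$$\Xi(h)=\iota(h)\xi\qquad\text{for }h\in E.$$
For $a\in U_1^2$, apply the previous step to the $2k$-tuple $(\Xi(h),\Xi(ha))$. We find an
element $\delta_0(a)\in H'$ such that the set
$$E_a=\{h\in E\mid ha\in E,\ \iota(ha)=\iota(h)\delta_0(a)\}$$
has measure greater than $1-4\epsilon$. This property determines $\delta_0(a)$, and $\delta_0$
is measurable. For $a,b\in U_1$, the set $E_a\cap E_ba^{-1}\cap E_{ab}$ has positive measure,
so $\delta_0(ab)=\delta_0(a)\delta_0(b)$. A measurable local homomorphism of Lie groups is
continuous near $1$, by the theorem of Steinhaus. It is therefore given, on a neighbourhood
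$U_2\subset U_1$ of $1$, by a homomorphism of Lie algebras $d\delta_0:\hf\to\hf'$.

Put $x_1=g_1x_0$. By Fubini's theorem, there are $h\in E$ and a set $C\subset U_2$ of positive
measure such that $h\in E_a$ for all $a\in C$. This gives
\begin{equation}\label{local}
\theta(hax_1)=\iota(h)\,\delta_0(a)\,\xi_1\qquad\text{for }a\in C.
\end{equation}
After removing a null set from $C$, we may assume that $\theta$ is injective on $hCx_1$.

\emph{It is an isomorphism.} Let $\kf\subset\hf$ and $\kf'\subset\hf'$ be the Lie algebras of
the stabilizers of $x_1$ and $\xi_1$. Let $v\in\hf$. For all small $s$, there is $a\in C$ with
$a\exp(sv)\in C$. By \eqref{local}, $\exp(sv)$ fixes $x_1$ if and only if $\delta_0(\exp(sv))$
fixes $\xi_1$. Hence $d\delta_0^{-1}(\kf')=\kf$. As $\kf$ contains no nonzero ideal of $\hf$,
the map $d\delta_0$ is injective, and $\dim H\le\dim H'$. The same reasoning applies to
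$\theta^{-1}$, so $d\delta_0$ is bijective.

The groups $H$ and $H'$ are connected with trivial centre, and their point stabilizers are
connected. So $\delta_0$ extends to an isomorphism $H\to H'$ that maps the stabilizer of $x_1$
onto that of $\xi_1$. The formula $j(hax_1)=\iota(h)\delta_0(a)\xi_1$, for $a\in H$, now
defines an isometry $j:X\to X'$. It is equivariant for the isomorphism
$$\delta(g)=\iota(h)\,\delta_0(h^{-1}gh)\,\iota(h)^{-1}.$$
By \eqref{local}, $j$ agrees with $\theta$ on a set $X_0$ of positive measure.

\emph{It matches the two groups.} If $\gamma\in\Gamma$ is close enough to $1$ in $H$, then
$X_0\cap\gamma^{-1}X_0$ has positive measure. On this set,
$\delta(\gamma)j(x)=\theta(\gamma x)\in\Gamma'j(x)$. So $\delta(\gamma)$ agrees with some
element of $\Gamma'$ on a set of positive measure, and $\delta(\gamma)\in\Gamma'$. Since
$\Gamma$ is dense in the connected group $H$, it is generated by such elements $\gamma$. Thus
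$\delta(\Gamma)\subset\Gamma'$. The same argument, applied to $\theta^{-1}$ on $j(X_0)$, gives
the reverse inclusion. Finally, the set where $\theta(x)\in\Gamma'j(x)$ is $\Gamma$-invariant
and contains $X_0$, so it is conull.
\end{proof}

\begin{lemma}\label{rational}
If $\delta:H\to H'$ is an isomorphism of Lie groups with $\delta(\Gamma)=\Gamma'$, then
$\delta|_\Gamma$ is the restriction of an isomorphism $G\to G'$ of algebraic groups over $\Q$.
\end{lemma}
\begin{proof}
Let $R\subset\End_\Q(\gf)$ be the $\Q$-algebra spanned by $\Ad(\Gamma)$. Write
$\gf=\bigoplus_i\gf_i$, with $\gf_i$ absolutely simple over a number field $F_i$. The elements
of $R$ act $F_i$-linearly on each $\gf_i$. The ideal $\hf\subset\gf\otimes\R$ contains
$\gf_i\otimes_{F_i}F_{i,v}$ for at least one archimedean place $v$ of each $F_i$. So $R$ acts
faithfully on $\hf$, and it is identified with the $\Q$-span of $\Ad(\Gamma)$ in
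$\End_\R(\hf)$. The same holds for the algebra $R'$ of the second datum.

Conjugation by $d\delta$ therefore gives an isomorphism of $\Q$-algebras $R\to R'$ that sends
$\Ad(\gamma)$ to $\Ad(\delta(\gamma))$. Since $\Gamma$ is Zariski dense in the adjoint group
$G$, we recover $G$ as the Zariski closure of $\Ad(\Gamma)$ in the unit group of $R$, and
likewise for $G'$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Write $\Mc=\Mc(\Gamma,\Omega)$ and $\Mc'=\Mc(\Gamma',\Omega')$. We may compose $\Theta$ with
inner automorphisms. Let $Y'\subset X'$ be a ball. The projection $\Theta(1_{Y'})$ is finite,
so it is unitarily conjugate to $1_Y$ for a ball $Y\subset X$ of the appropriate volume. We may
thus assume that $\Theta(1_{Y'})=1_Y$. By Theorem \ref{unique}, we may also assume that
$\Theta(L^\infty(Y'))=L^\infty(Y)$.

By ergodicity, there are partial isometries $s_n\in\Mc$ normalizing $L^\infty(X)$, with
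$s_n^*s_n=1_Y$ and $\sum_ns_ns_n^*=1$. Choose $s_n'\in\Mc'$ in the same way. The unitary
$\sum_ns_n\Theta(s_n')^*$ conjugates $\Theta(L^\infty(X'))$ onto $L^\infty(X)$. We may
therefore assume that $\Theta(a)=a\circ\theta$ for all $a\in L^\infty(X')$, where
$\theta:X\to X'$ is an orbit equivalence.

Proposition \ref{OE} and Lemma \ref{rational} give an isomorphism $\delta:G\to G'$ over $\Q$
with $\delta(\Gamma)=\Gamma'$. Since $\Gamma$ is dense in $H$, the isometry induced by $\delta$
is the map $j$ of Proposition \ref{OE}. The transformation $j^{-1}\circ\theta$ belongs to the
full group of $\Gamma$, so it is implemented by a unitary of $\Mc$. After conjugating by this
unitary, we have $\Theta(a)=a\circ j$. As $j$ preserves the volume, $\Theta$ preserves the
traces. \qed

\begin{cor}\label{corners}
If $M_t(\Gamma,\Omega)$ and $M_{t'}(\Gamma',\Omega')$ are isomorphic, then $t=t'$ and there is
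a $\Q$-isomorphism $G\to G'$ that maps $\Gamma$ onto $\Gamma'$. In particular, these
$\mathrm{II}_1$ factors have trivial fundamental group.
\end{cor}
\begin{proof}
Tensoring with $\Bc(\ell^2)$, we get an isomorphism of Hecke factors that maps a projection of
trace $t'$ to a projection of trace $t$. Apply Theorem \ref{thmA}.
\end{proof}

\section{BCM systems at infinite temperature}

Let $(\Dc,\Lc)$ be an admissible BCM pair. Put $G=\bG^{\mathrm{ad}}$, and let $X$ be a
connected component of $\bX$. Let $\bG(\Q)_+$ be the stabilizer of $X$ in $\bG(\Q)$, and let
$\Gamma$ be its image in $G(\Q)$. By the axioms of a Shimura datum, $(G,\Gamma)$ is a Hecke
datum with symmetric space $X$. We write $\Sh_K$ for the Shimura variety of level $K$, with the
metric of Subsection \ref{data}.

\subsection{Traces}

\begin{prop}\label{traces}
The algebra $\Ac(\Dc,\Lc)$ has extremal tracial states. Each of them generates a factor
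isomorphic to $M_t(\Gamma,\Omega)$, for some cocycle $\Omega$, with $t=\vol(\Sh_K)$.
\end{prop}
\begin{proof}
\emph{The fibre at $\rho=0$.} Let $Z_0$ be the quotient by $K^2$ of the set of pairs $(g,y)$
with $\rho=0$. Restriction is a surjective $*$-homomorphism $\Hc\to C_c(Z_0)$. Let $\mathbf Z$
be the centre of $\bG$, and put
$$\Lambda=\bG(\Q)_+/(\mathbf Z(\Q)\cap K),\qquad C=\mathbf Z(\Q)/(\mathbf Z(\Q)\cap K),$$
so that $\Gamma=\Lambda/C$. Choose representatives $g_1,\dots,g_h$ of
$\bG(\Q)_+\backslash\bG(\A_f)/K$, and let $\Lambda_i$ be the image of
$\bG(\Q)_+\cap g_iKg_i^{-1}$ in $\Lambda$. By admissibility, $\Lambda_i$ acts freely and
properly on $X$, and $\Sh_K=\bigsqcup_i\Lambda_i\backslash X$.

By \cite{De}, 2.1.10, the space $\Sh(\bG,\bX)$ is the quotient of $\bX\times\bG(\A_f)$ by
$\bG(\Q)$ and by the closure of $\mathbf Z(\Q)$. The stabilizers of $K$ in it are thus central,
and they act trivially on $K\backslash\bG(\A_f)$. For $g\in\bG(\A_f)$, write
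$g_jg^{-1}\in\gamma^{-1}g_iK$ with $\gamma\in\bG(\Q)_+$. The arrow $Kg$ with source $[x,g_j]$
then has target $[\gamma x,g_i]$, and the coset $Kg$ corresponds to the pair
$(i,\Lambda_i\gamma)$. This identifies $Z_0$ with the \'etale groupoid
$$\bigsqcup_{i,j}\ \Lambda_i\backslash\Lambda\times_{\Lambda_j}X,$$
whose unit space is $\Sh_K$.

The volume is invariant under this groupoid. So the normalized integral of $f(1,(0,y))$ over
$y\in\Sh_K$ is a trace on $\Hc$. It is an average of vector states of the representations
$\pi_{(0,y)}$, so it extends to a tracial state of $\Ac(\Dc,\Lc)$. The Krein-Milman theorem,
applied to the positive traces of norm at most $1$, then gives an extremal tracial state.

\emph{Every trace lives on this fibre.} Let $\tau$ be a tracial state. Since $K_\bM$ is a
compact open neighbourhood of $0$, we have $nK_\bM\subset K_\bM$ for all sufficiently divisible
integers $n$. For such $n$, the characteristic function of $\{(g,y)\mid g\in Kn\}$ is an
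isometry in the multiplier algebra. Its range projection $p_n$ is the characteristic function
of $nK_\bM\times\Sh(\bG,\bX)$. Hence $\tau(f)=\tau(fp_n)$ for all $f\in\Hc$.

Suppose that $f$ vanishes on $\rho=0$. As $n$ becomes more and more divisible, $fp_n$ tends to
$0$ uniformly, with support in a fixed compact set. It therefore tends to $0$ in norm, and
$\tau(f)=0$. So the GNS representation of $\tau$ factors through $C_c(Z_0)$, and $\tau$ defines
a tracial state of the full C*-algebra of $Z_0$.

\emph{Extremal traces.} By \cite{N2}, Theorem 1.3, a tracial state of the C*-algebra of a
second countable \'etale groupoid has the form
$$\tau(f)=\int\sum_{c}f(c)\,\tau_y(c)\,d\nu(y).$$
Here $\nu$ is an invariant probability measure on the unit space, $c$ runs over the isotropy
group of $y$, and $\tau_y$ is a tracial state of that group. In our case, the lifts of $\nu$ to
$X$ from the different components all coincide and form a $\Gamma$-invariant Radon measure.
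Since $\Gamma$ is dense in $H$, this measure is $H$-invariant. So $\nu$ is the normalized
volume, and almost every isotropy group equals $C$.

The elements of $C$ define central unitary multipliers. If $\tau$ is extremal, its GNS
representation is factorial, so they act by a character $\chi$ of $C$. Then $\tau_y=\chi$
almost everywhere. Let $\Omega$ be the image under $\chi$ of a cocycle for the central
extension $\Lambda$ of $\Gamma$, and let $D_i\subset X$ be a fundamental domain for
$\Lambda_i$. As a measured groupoid, $Z_0$ has one arrow from $x\in D_j$ to $\lambda x\in D_i$
for each $\lambda\in\Lambda$ with $\lambda x\in D_i$. The formula for $\tau$ thus identifies
the factor it generates with the corner of $\Mc(\Gamma,\Omega)\otimes\mathrm M_h(\C)$ by the
projection $\mathrm{diag}(1_{D_1},\dots,1_{D_h})$. This projection has trace $\vol(\Sh_K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

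Extremal tracial states exist by Proposition \ref{traces}, and an isomorphism of C*-algebras
maps them to extremal tracial states. So isomorphic C*-algebras do satisfy the hypothesis.

By Proposition \ref{traces} and Corollary \ref{corners}, we have
$\vol(\Sh_K)=\vol(\Sh_{K'})$, and there is an isomorphism $\delta:G\to G'$ over $\Q$. This
gives (1) and (3). The components of $\Sh_K$ and $\Sh_{K'}$ are the quotients of $X$ and $X'$
by torsion free arithmetic subgroups of $G(\Q)$ and $G'(\Q)$. The isomorphism $\delta$ maps
arithmetic subgroups to arithmetic subgroups, and any two arithmetic subgroups of $G'(\Q)$ are
commensurable. This gives (2). \qed

\subsection{Examples}

\begin{example}
For the Siegel pair of degree $g$, the adjoint group is $\mathrm{PGSp}_{2g}$. The factors at
infinite temperature are therefore not isomorphic for different values of $g$, even after
amplification. For the Hilbert modular pair of a totally real field $F$, the adjoint group is
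$\Res_{F/\Q}\PGL_2$. So each of these factors determines the field $F$.
\end{example}

\begin{example}
Theorem \ref{thmB} separates systems that have the same data at all finite places. Let $F$ be a
totally real cubic field that is not Galois over $\Q$, and let $v_1,v_2$ be two of its real
places. Let $D_i$ be the quaternion algebra over $F$ that is split at $v_i$ and at all finite
places, and ramified at the two other real places. Take $\bG_i=D_i^\times$ and
$V_i=\bM_i=D_i$. Both algebras $D_i\otimes\A_f$ are isomorphic to
$\mathrm M_2(F\otimes\A_f)$, so we may choose matching level structures. The two BCM systems
then have the same partition function, and both Shimura varieties are curves.

A $\Q$-isomorphism between the adjoint groups would be semilinear with respect to an
automorphism of $F$. Since $F$ has no nontrivial automorphism, it would give $D_1\cong D_2$
over $F$, which is false. So the two C*-algebras are not isomorphic, and neither are their
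factors at infinite temperature.
\end{example}

The proof of Theorem \ref{unique} uses two properties of the second Cartan subalgebra, namely
Lemma \ref{state} and Proposition \ref{gap}. We do not know whether they can be dispensed with.

\begin{question}
Is $L^\infty(X)$ the only Cartan subalgebra of a Hecke factor, up to unitary conjugacy?
\end{question}

\end{document}
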